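\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Mod}{\mathcal{M}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\epsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Hb}{\ol{\mathcal{H}}^{(d)}_{g,n}}
\newcommand{\strate}{\Pb\Omega^d\Mod_{g,n}(\kappa)}
\newcommand{\IVC}{\Pb\Omega^d\ol{\Mod}_{g,n}(\kappa)}
\newcommand{\DMC}{\ol{\Mod}^{d}_{g,n}(\kappa)}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
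\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Local structure of the Incidence Variety]{The local structure of the Incidence Variety Compactification of strata of $d$-differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the analytic local structure of the incidence variety compactification of a stratum of finite area $d$-differentials, and of the closure of the stratum in $\overline{\mathcal M}_{g,n}$, in every genus and at every point. Each germ is a finite union of sheets. Up to a smooth factor, each sheet is an explicit algebraic variety attached to the dual graph, whose definition involves no level structure. For Abelian differentials the sheets are Cohen--Macaulay and have determinantal equations, although the normalization is not Cohen--Macaulay in general. The way in which the sheets meet obeys Murphy's law: for every $d$, every singularity defined over $\mathbb Z$ occurs, up to a smooth factor, as the intersection of all the branches through a point where these branches are smooth.
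\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
\subsection{Statements of the main results}
Let $g\geq 0$, $d\geq 1$, and let $\kappa=(k_1,\dots,k_n)\in\Z^n$ satisfy $k_i>-d$, $\sum k_i=d(2g-2)$ and $2g-2+n>0$. The projectivized stratum $\strate$ parametrizes smooth pointed curves $(C,x_1,\dots,x_n)$ of genus $g$ with a $d$-differential of divisor $\sum k_ix_i$, up to a scalar. Let $\Hb\to\ol{\Mod}_{g,n}$ be the vector bundle with fibers $H^0(C,d\omega_C+(d-1)\sum x_i)$. The closure $\IVC$ of the stratum in $\Pb\Hb$ is its {\em Incidence Variety Compactification}. We write $\DMC$ for the closure of the stratum in $\ol{\Mod}_{g,n}$. Both closures carry the reduced structure. Their germs are always taken in the orbifold chart given by the Kuranishi space, and a {\em branch} is an irreducible component of a germ.

Nguyen~\cite{Ng} identified $\IVC$ with an explicit blow-up of $\ol{\Mod}_{0,n}$ when $g=0$, and pointed out that little is known about its local structure in general. This paper describes that structure.

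Consider a point $\yy=(\xx,[q])$ of $\Pb\Hb$, where $\xx=(C,x_1,\dots,x_n)$. Let $V$, $E$, $H$ be the sets of vertices, edges and half-edges of the dual graph $\Gamma$ of $C$. Marked points are not counted as half-edges. A vertex $v$ gives a component $C_v$ of the normalization of $C$. A half-edge $h$ has a vertex $v(h)$ and an opposite half-edge $\bar h$, and gives a point $y_h\in C_{v(h)}$.

A {\em twist} at $\xx$ is a function $m:H\to\Z$ with $m_{\bar h}=-m_h$ such that each $C_v$ carries a $d$-differential $q_v$ with
\begin{equation}\label{eq:twist}
\mathrm{div}(q_v)=\sum_{x_i\in C_v}k_ix_i+\sum_{v(h)=v}(m_h-d)y_h .
\end{equation}
It is a twist at $\yy$ if moreover $q_{|C_v}=S^0_vq_v$ for some constants $S^0_v\in\C$. Fix a twist and the $q_v$. Call $v$ {\em Abelian} if $q_v$ is the $d$-th power of a meromorphic $1$-form $\omega_v$. Put $R=\{h\in H:\ d\mid m_h\}$. For $h\in R$ choose a $d$-th root of $q_{v(h)}$ near $y_h$, taking $\omega_{v(h)}$ if $v(h)$ is Abelian, and let $r^0_h$ be its residue.

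We introduce variables $[S]\in\Pb(\C^V)$, $t\in\C^E$ and $r\in\C^R$, with $r_h\neq0$ when $m_h=0$. We write $t_h=t_e$ if $h$ belongs to the edge $e$. Consider the equations
\begin{align}
S_{v(\bar h)}&=t_h^{m_h}S_{v(h)} &&\text{if } m_h>0,\label{eq:E1}\\
r_h&=-t_h^{m_h/d}\,r_{\bar h} &&\text{if } m_h>0 \text{ and } h\in R,\label{eq:E2}\\
S_{v(h)}r_h^d&=S_{v(\bar h)}(-r_{\bar h})^d &&\text{if } m_h=0,\label{eq:E3}\\
\textstyle\sum_{v(h)=v}r_h&=0 &&\text{if $v$ is Abelian.}\label{eq:E4}
\end{align}
Let $Y^*_m$ be the set of solutions with all $S_v$ and all $t_e$ non-zero, and let $Y_m$ be its closure. A twist at $\yy$ is {\em admissible} if $Y_m$ contains the point $y_m=([S^0],0,r^0)$. Similarly, let $Y'_m$ be the closure of the image of $Y^*_m$ under the projection forgetting $[S]$. A twist at $\xx$ is admissible if $Y'_m$ contains $y'_m=(0,r^0)$.

\begin{Theorem}\label{th:local}\hfill
\begin{itemize}
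\item[(i)] There are finitely many admissible twists at $\yy$. The germ of $\IVC$ at $\yy$ is a union of germs $\Zc_m$ indexed by these twists. Each $\Zc_m$ is a union of branches, and each branch lies in exactly one $\Zc_m$.
\item[(ii)] For each admissible twist there are an integer $N$ and an isomorphism of analytic germs
$$\Zc_m\times(\C^{|V|},0)\simeq (Y_m,y_m)\times(\C^N,0),$$
under which $t_e$ is, up to a unit, the smoothing parameter of the node $e$.
\item[(iii)] The same statements hold for the germ of $\DMC$ at $\xx$, with $(Y'_m,y'_m)$ in place of $(Y_m,y_m)$.
\end{itemize}
\end{Theorem}

We call the germs $\Zc_m$ the {\em sheets}. No normalization and no blow-up is taken in Theorem~\ref{th:local}, so it gives the local rings of the sheets themselves. These rings are often neither normal nor toric. Nevertheless we have

\begin{Theorem}\label{th:CM}\hfill
\begin{itemize}
\item[(a)] Let $d=1$. Every sheet of $\IVC$ and of $\DMC$ is Cohen--Macaulay, and the ideals of $Y_m$ and $Y'_m$ are generated by the minors listed in Proposition~\ref{prop:CM}. Each of the two closures is the image of a Cohen--Macaulay analytic Deligne--Mumford stack under a finite unramified morphism which is an isomorphism over the stratum.
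\item[(b)] For all $d$, every sheet of $\IVC$ is the image of a Cohen--Macaulay space under a finite morphism which is an isomorphism over the stratum.
\item[(c)] For $d=1$, $g=14$ and $\kappa=(1^{26})$, the normalization of $\IVC$ is not Cohen--Macaulay. For $d=2$, $g=2$ and $\kappa=(1^4)$, there is a sheet which is not Cohen--Macaulay.
\end{itemize}
\end{Theorem}

It remains to ask how the sheets meet. Our last result shows that this can be as complicated as algebraic geometry allows.

\begin{Theorem}\label{th:Murphy}
Let $d\geq1$, let $T$ be a scheme of finite type over $\Z$, and let $p\in T(\C)$. There are infinitely many $g$ with the following property. Let $\kappa$ be any signature in genus $g$ if $d=1$, and let $\kappa=(1,\dots,1)$ if $d\geq2$. Then $\IVC$ has a point at which all the branches are smooth, and at which the scheme-theoretic intersection $I$ of all the branches satisfies
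$$I\times(\C^a,0)\simeq (T_\C,p)\times(\C^b,0)\quad\text{for some } a,b\geq0.$$
\end{Theorem}

\subsection{Motivations and related works}
The incidence variety compactification was introduced by Gendron~\cite{Gen} and by Bainbridge--Chen--Gendron--Grushevsky--M\"oller~\cite{BCGGM1,BCGGM2}. The last two papers characterize its points by the existence of a twisted differential and a level structure on $\Gamma$ satisfying the global residue condition. This determines the closure as a set. The spaces of multi-scale differentials~\cite{BCGGM3,CMZ} are smooth orbifolds that dominate it. By Chen--Grushevsky--Holmes--M\"oller--Schmitt~\cite{CGHMS}, for $d=1$ their coarse versions are normalized blow-ups of its normalization. These modifications lose sight of the local rings of $\IVC$. To our knowledge, those rings had not been determined at all points outside the genus zero case of~\cite{Ng}.

Twists go back to Farkas--Pandharipande~\cite{FP}. The binomial relations among the $t_e$ that follow from \eqref{eq:E1} appear in the extension of the double ramification locus by Holmes~\cite{Hol}, and Holmes--Schmitt~\cite{HS} studied the infinitesimal structure of that locus. It has in general extra components inside the boundary. In our models these components are removed by passing to the closure of $Y^*_m$.

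The proof of Theorem~\ref{th:local} uses plumbing, the normal form on a neck from~\cite{BCGGM1,BCGGM2}, and a version of the period coordinates of Veech~\cite{Vee}. It differs from earlier plumbing constructions in that each component has its own scale, and the residues at the {\em upper} ends of the nodes are treated as free parameters. The gluing conditions then become exactly the polynomial equations \eqref{eq:E1}--\eqref{eq:E4}. These exhibit $Y_m$, for $d=1$, as a flat cover of the closure of a linear space in a product of projective lines. Theorem~\ref{th:CM} follows from what Brion~\cite{Bri} and Li~\cite{Li} proved about such closures. Theorem~\ref{th:Murphy} rests on Vakil's theorem~\cite{Vak} on Hilbert schemes of smooth curves.

\subsection{Organization}
In \textsection\ref{sec:models} we study the varieties $Y_m$. In \textsection\ref{sec:components} we deform the pairs $(C_v,q_v)$, and in \textsection\ref{sec:proof:local} we glue these deformations to prove Theorem~\ref{th:local}. Theorems~\ref{th:CM} and~\ref{th:Murphy} are proved in \textsection\ref{sec:proof:CM} and \textsection\ref{sec:Murphy}.

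\section{The model varieties}\label{sec:models}
\subsection{Finiteness of admissible twists}
The following argument is essentially the one in~\cite{FP}.

\begin{Lemma}\label{lm:finite}
If $m$ is admissible at $\xx$ or at $\yy$, then $\Gamma$ has no closed oriented path along which all the $m_h$ are non-negative and one is positive. There are finitely many admissible twists.
\end{Lemma}
\begin{proof}
Let $(t,r)$ tend to $(0,r^0)$ along $Y^*_m$. By \eqref{eq:E1} and \eqref{eq:E3}, the ratio $S_{v(\bar h)}/S_{v(h)}$ tends to $0$ if $m_h>0$, and stays bounded if $m_h=0$. The product of these ratios along a closed path is $1$, which gives the first claim. Hence $m$ is an integral flow without directed cycles. Its divergence $\sum_{v(h)=v}m_h$ at each vertex is prescribed by the degree of \eqref{eq:twist}. Such a flow is a sum of paths from sources to sinks, so $|m_h|$ is bounded by the sum of the positive divergences.
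\end{proof}

\subsection{Closures of linear spaces}
We will use the following result.

\begin{Theorem}[Li~\cite{Li}]\label{th:Li}
Let $\alpha_i$ and $\beta_i\neq0$, for $1\leq i\leq M$, be linear forms on a finite dimensional complex vector space $L$. Let $X\subset\C^M$ be the closure of the image of the rational map $(\alpha_i/\beta_i)_i$, and let $\eta_1,\dots,\eta_M$ be the coordinates of $\C^M$. For $\varnothing\neq J\subset\{1,\dots,M\}$ put $\delta(J)=\dim\mathrm{span}\{\alpha_i,\beta_i:\ i\in J\}$. Then $X$ is Cohen--Macaulay. Its ideal is generated by the minors of size $\delta(J)$ of the matrices with rows $(\alpha_i-\eta_i\beta_i)_{i\in J}$.
\end{Theorem}

Indeed, after discarding the constant coordinates, $X$ is an affine chart of the closure of the image of a map $\Pb(L)\dashrightarrow(\Pb^1)^M$ given by linear projections. The statement is then the main theorem of~\cite{Li} together with the description of the ideal in \textsection\textsection2 and~4 of that paper. The Cohen--Macaulay property is a case of Brion's theorem on multiplicity-free subvarieties~\cite[Th.~1]{Bri}.

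Fix $v_0\in V$. In the rest of this section we restrict $Y_m$ to the chart $S_{v_0}=1$.

\begin{Proposition}\label{prop:CM}\hfill
\begin{itemize}
\item[(i)] There is a finite surjective morphism $\widetilde Y_m\to Y_m$ from a reduced Cohen--Macaulay scheme. It is an isomorphism over $Y^*_m$, and the preimage of $Y^*_m$ is dense.
\item[(ii)] Let $d=1$. Then $Y_m$ and $Y'_m$ are Cohen--Macaulay. Let $s_v,\rho_h$ be the natural linear forms on $L=\C^V\oplus H_1(\Gamma,\C)$. The ideal of $Y_m$ is generated by the minors of Theorem~\ref{th:Li} formed from the rows
$$s_v-S_vs_{v_0}\ \ (v\in V),\qquad s_{v(\bar h)}-t_h^{m_h}s_{v(h)}\ \ (m_h>0),\qquad \rho_h-r_hs_{v(h)}\ \ (h\in H).$$
For $Y'_m$ one omits the rows of the first kind.
\end{itemize}
\end{Proposition}
\begin{proof}
Let $\zeta=(\zeta_h)_{h\in R}$ be a family of $d$-th roots of unity with $\zeta_{\bar h}=\zeta_h^{-1}$. Define
$$F_\zeta=\Big\{\rho\in\C^R:\ \rho_h+\zeta_h\rho_{\bar h}=0\ \text{ for } h\in R,\quad \sum_{v(h)=v}\rho_h=0\ \text{ for Abelian } v\Big\}.$$
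Apply Theorem~\ref{th:Li} to $L=\C^V\oplus F_\zeta$ and to the ratios
$$s_v/s_{v_0},\qquad \sigma_h=s_{v(\bar h)}/s_{v(h)}\ \ (m_h>0),\qquad r_h=\rho_h/s_{v(h)}\ \ (h\in R).$$
Let $X_\zeta$ be the open part of the resulting variety where $r_h\neq0$ for $m_h=0$. We normalize $s_{v_0}=1$. Let $\widehat Y_\zeta\subset X_\zeta\times\C^E$ be the subscheme defined by the following equations, one for each $h$ with $m_h>0$:
\begin{equation}\label{eq:Kummer}
t_h^{m_h/d}=\zeta_h\sigma_h\ \text{ if } h\in R,\qquad t_h^{m_h}=\sigma_h^d\ \text{ if } h\notin R.
\end{equation}
Let $E_0$ be the set of edges on which $m$ vanishes. Then $\widehat Y_\zeta$ is finite and flat over $X_\zeta\times\C^{E_0}$. Hence it is Cohen--Macaulay, and each of its components dominates the base. It is \'etale over the dense open set where no $s_v$ vanishes, so it is reduced. The locus where no $s_v$ and no $t_e$ vanishes is dense in it.

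Setting $S_v=s_v^d$ gives a morphism $\coprod_\zeta\widehat Y_\zeta\to Y_m$. It is finite, because $s_v$ and $\sigma_h$ are integral over $\Oc(Y_m)$. Take a point of $Y^*_m$ and $d$-th roots $s_v$ of the $S_v$ with $s_{v_0}=1$. By \eqref{eq:E1}--\eqref{eq:E4} there is exactly one $\zeta$ such that \eqref{eq:Kummer} holds and $(s_{v(h)}r_h)_h\in F_\zeta$. The group $G=(\Z/d)^{V\setminus\{v_0\}}$ acts on $\coprod\widehat Y_\zeta$ by changing the roots, and changing $\zeta$ and $\sigma$ accordingly. We have just seen that our morphism is a $G$-torsor over $Y^*_m$. The quotient $\widetilde Y_m$ by $G$ is Cohen--Macaulay by~\cite{HE}, which proves (i).

If $d=1$, then $G$ is trivial, there is a single $\zeta$, and $F_\zeta=H_1(\Gamma,\C)$. Since $\sigma_h=t_h^{m_h}$, we get $\widehat Y_\zeta=Y_m$. The ideal of this reduced scheme is obtained from that of $X_\zeta$ by substituting $t_h^{m_h}$ for $\sigma_h$. The same argument without the ratios $s_v/s_{v_0}$ applies to $Y'_m$.
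\end{proof}

\subsection{Examples}
Let $g=0$, and let $C$ consist of a central component $C_0$ joined to components $C_1,\dots,C_k$. Suppose that the twist takes a value $m_j>0$ at the node on $C_j$, for each $j\geq1$. Then \eqref{eq:E1} reads $S_0=t_1^{m_1}S_1=\dots=t_k^{m_k}S_k$. These are the equations of the blow-up in~\cite[\textsection6]{Ng}.

Let $d=1$, and suppose that all the edges at a vertex $v$ go to the same vertex $v'$, with $m>0$ on the side of $v$. Let $h_1,\dots,h_k$ be their half-edges at $v'$. Then $\sum\rho_{h_j}=0$ on $H_1(\Gamma,\C)$. For the rows $\rho_{h_j}-r_{h_j}s_{v'}$ we have $\delta=k$, and the determinant is $\pm\sum r_{h_j}$. This is the simplest global residue condition of~\cite{BCGGM1}.

\section{Deformations of the components}\label{sec:components}
\subsection{Normal coordinates}\label{subsec:normal}
For $m\in\Z$ and $r\in\C$, with $r=0$ unless $d\mid m$, put
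$$\varphi_{m,r}(z)=\big(\sgn(m)z^{m/d}+r\big)\frac{dz}{z},\qquad \sgn(0)=0 .$$
Its $d$-th power is single valued. If $zz'=t$, $m>0$ and $\ell=m/d$, then
\begin{equation}\label{eq:glue}
\varphi^d_{m,-t^{\ell}r}(z)=z^m(1-rz'^{\ell})^d\Big(\frac{dz}{z}\Big)^d=t^m\varphi^d_{-m,r}(z').
\end{equation}
For $m=0$ we have $\varphi_{0,r}(z)=\varphi_{0,-r}(z')$. For $\lambda$ near $1$,
\begin{equation}\label{eq:scale}
\lambda\,\varphi_{m,r}(z)=\varphi_{m,\lambda r}(\lambda^{d/m}z),
\end{equation}
where $\lambda^{d/m}$ means $1$ if $m=0$.

The normal forms in the next lemma are those of~\cite{BCGGM1,BCGGM2}. We include the proof because we need to control the coordinates on the central fiber. Throughout, $\tau$ is a parameter in a small disc, and domains are shrunk slightly when needed.

\begin{Lemma}\label{lm:normal}
Let $\ell=m/d$.
\begin{itemize}
\item[(a)] Let $\omega=u^\ell\phi(u)\,du/u$ with $\phi$ holomorphic and non-vanishing. Near $0$ there is a coordinate $z$ with $\omega=\varphi_{m,r}(z)$, where $r$ is the residue of $\omega$ if $d\mid m$. Suppose that $\phi$ depends holomorphically on $\tau$, and that $u$ is such a coordinate for $\tau=0$. Then $z$ can be chosen holomorphic in $\tau$, with $z=u$ for $\tau=0$.
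\item[(b)] Let $m\geq0$, and let $\omega=u^\ell\phi\,du/u$ be a relative form on the family $uu'=t(\tau)$, where $t(0)=0$ and $\phi$ is holomorphic and non-vanishing. Suppose that $\phi_{|\tau=0}$ equals $1-r^0u'^\ell$ if $m>0$, and $r^0$ if $m=0$. Then there are holomorphic functions $\beta(u,u',\tau)$ and $r(\tau)$, with $\beta_{|\tau=0}=0$ and $r(0)=r^0$, such that in the coordinates $z=ue^\beta$, $z'=u'e^{-\beta}$
$$\omega=z^\ell(1-rz'^\ell)\frac{dz}{z}\ \text{ if } m>0,\qquad \omega=r\frac{dz}z\ \text{ if } m=0.$$
Here $r^0$ and $r$ are zero unless $d\mid m$.
\end{itemize}
\end{Lemma}
\begin{proof}
(a) Termwise integration gives $\omega=d(u^\ell G)+r\,du/u$ with $G$ holomorphic. The coordinate $z=ue^\beta$ works if $e^{\ell\beta}/|\ell|+ru^{-\ell}\beta=G$, or $r\beta=G$ when $\ell=0$. The implicit function theorem solves this equation. In the second situation $\beta=0$ is a solution for $\tau=0$, and the derivative in $\beta$ along it is $\phi\neq0$.

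(b) Write $\phi=\sum_{i\geq0}a_i(\tau)u^i+\sum_{i\geq1}b_i(\tau)u'^i$. For $\ell>0$ put $r=-b_\ell$, which is zero if $\ell\notin\Z$, and
$$G=\sum_{i\geq0}\frac{a_i}{\ell+i}u^i+\sum_{i\geq1,\ i\neq\ell}\frac{b_i}{\ell-i}u'^i .$$
Then $\omega=d(u^\ell G)-rt^\ell du/u$, and we need $e^{\ell\beta}/\ell-ru'^\ell\beta=G$. For $\tau=0$ we have $G=1/\ell$. So $\beta=0$ is a solution, and the derivative in $\beta$ along it is $1-r^0u'^\ell\neq0$. The implicit function theorem applies again. For $\ell=0$ take $r=a_0$ and $r\beta=\sum_{i\geq1}(a_iu^i-b_iu'^i)/i$.
\end{proof}

Fix a twist $m$ at $\xx$, not necessarily admissible, and put $m_{x_i}=k_i+d$. We identify $h$ with the point $y_h$. At each marked point or half-edge $p$ of $C_v$, choose a coordinate $z_p$ with $q_v=\varphi^d_{m_p,r^0_p}(z_p)$, where $r^0_p=0$ for $p\notin R$. For $h\in R$ we ask that $\varphi_{m_h,r^0_h}(z_h)$ be the root chosen in \textsection\ref{sec:intro}.

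Let $\Uc$ be the Kuranishi space of $\xx$. Near a node, its universal curve has an equation $u_hu_{\bar h}=\tau_e$, where $\tau_e$ is the smoothing parameter. We may assume that $u_h$ and $u_{\bar h}$ restrict to $z_h$ and $z_{\bar h}$ on $C$. Indeed, if $z_h=u_hf(u_h)$ and $z_{\bar h}=u_{\bar h}\bar f(u_{\bar h})$ on $C$, replace $u_h$ and $u_{\bar h}$ by $u_hf(u_h)\bar f(0)/\bar f(u_{\bar h})$ and $u_{\bar h}\bar f(u_{\bar h})f(0)/f(u_h)$.

Finally, fix $\eps>0$ so small that all the $z_p$ and $u_h$ are defined up to radius $3\eps$, and that $|r^0_h|(3\eps)^{|m_h|/d}<1$ when $m_h<0$. We also ask that the corresponding discs be disjoint.

\subsection{Deformations with free residues}\label{subsec:vertex}
Fix a vertex $v$, and let $\Sigma\subset C_v$ be the set of its marked points and half-edges. Let $\Rc_v\subset\C^{R\cap\Sigma}$ be the subspace $\sum r_h=0$ if $v$ is Abelian, and the whole space otherwise. We set $r_p=0$ for $p\in\Sigma\setminus R$.

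Let $C^\circ_v$ be the complement in $C_v$ of the discs $|z_h|\leq\eps/4$, for $h\in H\cap\Sigma$. A {\em collared deformation} is a holomorphic deformation $(C^\circ_\tau,x_i,q_\tau,z_h)$ of $(C^\circ_v,x_i,q_v,z_h)$ such that $\mathrm{div}(q_\tau)=\sum k_ix_i$ and $q_\tau=\varphi^d_{m_h,r_h(\tau)}(z_h)$ on the boundary collars. We use two operations on collared deformations.
\begin{itemize}
\item {\em Translating} $z_h$ means composing it with the flow, for a time $b(\tau)$ with $b(0)=0$, of the vector field dual to $\varphi_{m_h,r_h}$.
\item {\em Rescaling} means replacing $(q_\tau,z_h,r_h)$ by $(\lambda^dq_\tau,\lambda^{d/m_h}z_h,\lambda r_h)$, where $\lambda=\lambda(\tau)$ and $\lambda(0)=1$.
\end{itemize}

\begin{Proposition}\label{prop:vertex}
There is a deformation $(C_w,\Sigma,q_w,z_p)$ of $(C_v,\Sigma,q_v,z_p)$ over a smooth germ $(W_v,w^0)$ with the following properties. The meromorphic $d$-differential $q_w$ equals $\varphi^d_{m_p,r_p(w)}(z_p)$ on $|z_p|<\eps$, and has no zeros or poles outside these discs. Moreover:
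\begin{itemize}
\item[(i)] $(\lambda,w)\mapsto\lambda r(w)$ is a submersion from $(\C^*,1)\times W_v$ to $\Rc_v$;
\item[(ii)] if $\dot w\in T_{w^0}W_v$ satisfies $\dot r_h=0$ whenever $m_h>0$, and induces the trivial first order deformation of $(C_v,\Sigma)$, then $\dot w=0$;
\item[(iii)] every collared deformation is induced by a map $\tau\mapsto w(\tau)\in W_v$, after translating the $z_h$ with $h\in R$ and $m_h\leq0$, and then rescaling;
\item[(iv)] the subspace $\{r_h=0\text{ for all } m_h>0\}$ of $W_v$ is smooth. It embeds in the Kuranishi space of $(C_v,\Sigma)$, with image the set of pointed curves carrying a $d$-differential with the same orders as $q_v$.
\end{itemize}
\end{Proposition}
\begin{proof}
{\em Construction.} Complete the discs $U_p=\{|z_p|<\eps\}$ to a finite cover $(U_a)$ of $C_v$ whose non-empty intersections are contractible. We take the sets $U_a$ with $a\notin\Sigma$ to be small discs, disjoint from $\{|z_p|\leq\eps/2\}$, with coordinates $z_a$ such that $q_v=(dz_a)^d$. For $r\in\C^{R\cap\Sigma}$ put
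$$f^r_a=z_a\ \ (a\notin\Sigma),\qquad f^r_p=\frac{d}{|m_p|}z_p^{m_p/d}+r_p\log z_p\ \ (p\in\Sigma),$$
where the first term of $f^r_p$ is omitted if $m_p=0$. Thus $df^r_p=\varphi_{m_p,r_p}(z_p)$. Fix branches of these functions on each $U_a\cap U_b$. The transition maps of $C_v$ then take the form
\begin{equation}\label{eq:transition}
f^r_a=\zeta_{ab}f^r_b+c_{ab},
\end{equation}
with $\zeta_{ab}^d=1$ and with $(c,r)$ equal to some $w^0=(c^0,r^0)$.

Keep the $\zeta_{ab}$ fixed. For $w=(c,r)$ near $w^0$, equation \eqref{eq:transition} defines new transition maps. Two branches of $f^r_p$ differ by a root of unity factor or by a term in $2\pi\imath r_p\Z$. Hence the cocycle condition on triple intersections is a system of linear equations in $w$. Let $Z^1$ be its space of solutions. Regluing gives a holomorphic family $(C_w,\Sigma,q_w,z_p)$ over the germ $(Z^1,w^0)$, where $q_w=(df^r_a)^d$ on $U_a$.

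Let $B^1\subset Z^1$ consist of the vectors with $r=0$ and $c_{ab}=b_a-\zeta_{ab}b_b$. Here the $b_a$ are constants, and for $p\in\Sigma$ we require $b_p=0$ unless $p\in R$ and $m_p\leq0$. Adding such a vector to $w$ amounts to translating the coordinates. Next, multiply $q_w$ by $\lambda^d$, the $z_a$ with $a\notin\Sigma$ by $\lambda$, and the $z_p$ by $\lambda^{d/m_p}$. By \eqref{eq:scale} this defines a local holomorphic action $w\mapsto\lambda*w$ of $\C^*$ on $Z^1$, with $r(\lambda*w)=\lambda r(w)$. Let $\xi$ be its generator at $w^0$. We take for $W_v$ an affine subspace of $Z^1$ through $w^0$ whose direction is complementary to $B^1+\C\xi$. Then
\begin{equation}\label{eq:slice}
(\C^*,1)\times W_v\times(B^1,0)\to Z^1,\qquad(\lambda,w,b)\mapsto\lambda*w+b
\end{equation}
is a submersion.

(i) Since $r$ vanishes on $B^1$, it suffices by \eqref{eq:slice} to show that $r(Z^1)=\Rc_v$. If $v$ is Abelian, the forms $df^r_a$, multiplied by fixed roots of unity, glue to a $1$-form on $C_w$ deforming $\omega_v$. The residue theorem then gives $r(Z^1)\subset\Rc_v$.

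Conversely, let $r\in\Rc_v$. Let $\mathbb L$ be the rank one local system on $C_v\setminus\Sigma$ in which $q_v^{1/d}$ takes its values. We look for a smooth closed $\mathbb L$-valued $1$-form $\theta$ equal to $(r_p-r^0_p)dz_p/z_p$ on each $U_p$. The obstruction lies in $H^2_c(C_v\setminus\bigcup\ol{U}_p,\mathbb L)$. This group vanishes if $\mathbb L$ is non-trivial, that is, if $v$ is not Abelian. Otherwise the obstruction is a multiple of $\sum(r_p-r^0_p)=0$. So $\theta$ exists. Take local primitives $F_a$ of $q_v^{1/d}+\theta$, with $F_p=f^r_p$. The constants $c_{ab}=F_a-\zeta_{ab}F_b$ give an element $(c,r)$ of $Z^1$.

(ii) Over $\C[\varepsilon]/(\varepsilon^2)$, the divisor of $q_w$ is still $\sum(m_p-d)p$. After trivializing the deformation of $(C_v,\Sigma)$, we see that $q_w$ is a constant multiple of $q_v$. So for some $\lambda\in\C$ the vector $(\dot c,\dot r)=\dot w-\lambda\xi$ induces the trivial deformation of $(C_v,\Sigma,q_v)$. Residues are invariant, so $\dot r=0$. The trivialization is given on $U_a$ by a holomorphic vector field $\xi_a$ that preserves $q_v$ and vanishes on $\Sigma$. Thus $b_a=\xi_af^{r^0}_a$ is constant, and $\dot c_{ab}=\pm(b_a-\zeta_{ab}b_b)$. The field dual to $\varphi_{m_p,r^0_p}$ is single valued, holomorphic and zero at $p$ only if $d\mid m_p$ and $m_p\leq0$. So $b_p=0$ at all the other points of $\Sigma$. Hence $\dot w\in B^1+\C\xi$, which forces $\dot w=0$.

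(iii) Extend the coordinates $z_a$ with $a\notin\Sigma$, and the $z_{x_i}$, to normal coordinates for $q_\tau$, using Lemma~\ref{lm:normal}(a) for the latter. The transition maps have the form \eqref{eq:transition}, and define an arc in $Z^1$ through $w^0$. Lift this arc through the submersion \eqref{eq:slice}.

(iv) The subspace is affine, and it embeds by (ii). Its image lies in the stated set. By Lemma~\ref{lm:normal}(a) and the proof of (iii), the image contains every arc of that set through the base point. So the two germs agree.
\end{proof}

\section{Proof of Theorem~\ref{th:local}}\label{sec:proof:local}
\subsection{Plumbing}
Let $m$ be an admissible twist at $\yy$, and put $W=\prod_vW_v$. Let $\Yc_m$ be the germ at $(w^0,[S^0],0)$ of the complex space
$$\{(w,[S],t)\in W\times\Pb(\C^V)\times\C^E:\ ([S],t,r(w))\in Y_m\},$$
and let $\Yc^*_m\subset\Yc_m$ be the preimage of $Y^*_m$.

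\begin{Lemma}\label{lm:product}
For some $N$ there is an isomorphism $\Yc_m\times(\C^{|V|},0)\simeq(Y_m,y_m)\times(\C^N,0)$ that preserves each $t_e$ and each ratio of the $S_v$ up to a unit. In particular $\Yc_m$ is reduced and $\Yc^*_m$ is dense in it.
\end{Lemma}
\begin{proof}
By \eqref{eq:E4} and Proposition~\ref{prop:vertex}(i), the germ
$$\big\{(\lambda,w,[S],t):\ \lambda\in((\C^*)^V,1),\ \ \big([S],t,(\lambda_{v(h)}r_h(w))_h\big)\in Y_m\big\}$$
is the product of $(Y_m,y_m)$ with a smooth germ. The equations \eqref{eq:E1}--\eqref{eq:E4}, and hence $Y_m$, are invariant under
$$S_v\mapsto\lambda_v^{-d}S_v,\qquad r_h\mapsto\lambda_{v(h)}r_h,\qquad t_h\mapsto(\lambda_{v(h)}/\lambda_{v(\bar h)})^{d/m_h}t_h .$$
So the same germ is also isomorphic to $\Yc_m\times((\C^*)^V,1)$.
\end{proof}

Given $(w,t)$, remove the discs $|z_h|\leq\eps/2$ from the curves $C_{w_v}$, and glue in the necks
$$\{z_hz_{\bar h}=t_h,\ \ |z_h|,|z_{\bar h}|<\eps\}.$$
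This is a deformation of $\xx$, classified by a map $\psi:W\times(\C^E,0)\to\Uc$. The function $\psi^*\tau_e$ is a unit times $t_e$. Over $\Yc_m$, equations \eqref{eq:E1}--\eqref{eq:E3} and \eqref{eq:glue} show that the differentials $S_vq_{w_v}$ match on the necks. They extend there as holomorphic sections of the $d$-th power of the relative dualizing sheaf. We obtain a morphism
$$\Psi_m:\Yc_m\to(\Pb\Hb,\yy).$$

\begin{Proposition}\label{prop:embedding}
The morphism $\Psi_m$ is a closed embedding of germs. It maps $\Yc^*_m$ into $\strate$, and hence $\Yc_m$ into $\IVC$.
\end{Proposition}
\begin{proof}
Over $\Yc^*_m$ the curve is smooth. By \eqref{eq:glue} and the choice of $\eps$, the differential has no zero on the necks. So its divisor is $\sum k_ix_i$.

It remains to show that $d\Psi_m$ is injective on the Zariski tangent space. Normalize $S_{v_0}$ to be constant, for some $v_0$ with $S^0_{v_0}\neq0$, and let $(\dot w,\dot S,\dot t)$ be in the kernel. Since $\psi^*\tau_e$ is a unit times $t_e$, we have $\dot t=0$. Equation \eqref{eq:E2} holds on $\Yc_m$, so $\dot r_h=0$ whenever $m_h>0$. The first order deformation of $\xx$ is trivial, hence so is that of each $(C_v,\Sigma)$. Proposition~\ref{prop:vertex}(ii) gives $\dot w=0$. The first order variation of the differential is then $(\dot S_vq_v)_v$, so $\dot S=0$.
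\end{proof}

We define $\Zc_m=\Psi_m(\Yc_m)$.

\subsection{Lifting of arcs}

\begin{Proposition}\label{prop:arcs}
Let $\gamma$ be a holomorphic arc in $\Pb\Hb$ with $\gamma(0)=\yy$ and $\gamma(\tau)\in\strate$ for $\tau\neq0$. Then $\gamma$ lies in $\Zc_m$ for some admissible twist $m$.
\end{Proposition}
\begin{proof}
The arc gives a family of stable curves with normal total space, and a relative $d$-differential $q_\tau$ with $q_0=q$.

{\em Step 1: the twist.} Let $n_v$ be the vanishing order of $q_\tau$ along $C_v$. Near a smooth point of $C$ on $C_v$, the divisor of $\tau^{-n_v}q_\tau$ is $\sum k_ix_i$. Define $m_h$ so that $(\tau^{-n_v}q_\tau)_{|C_v}$ has order $m_h-d$ at $y_h$. Near the node $u_hu_{\bar h}=t(\tau)$ write
$$q_\tau=\tau^{n_{v(h)}}u_h^{m_h}\Phi\cdot(du_h/u_h)^d .$$
The divisor of the meromorphic function $\Phi$ is a multiple of the branch $u_h=0$. By normality, $\Phi$ or $1/\Phi$ is holomorphic. The restriction of $\Phi$ to the other branch is finite and non-zero at the node, so $\Phi$ is a unit. It follows that $m_{\bar h}=-m_h$ and
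\begin{equation}\label{eq:orders}
n_{v(\bar h)}=n_{v(h)}+m_h\,\mathrm{ord}_\tau t.
\end{equation}
Thus $m$ is a twist at $\yy$. From now on we use the data fixed for $m$ in \textsection\ref{subsec:normal}. Let $S_v(\tau)$ be the constant multiple of $\tau^{n_v}$ for which $q_\tau/S_v$ restricts to $q_v$ on $C_v$. Then $S_v(0)=S^0_v$.

{\em Step 2: the necks.} On each edge choose $h$ with $m_h\geq0$. The coordinates $u_h,u_{\bar h}$ restrict to normal coordinates on $C$, so Lemma~\ref{lm:normal}(b) applies to a $d$-th root of $q_\tau/S_{v(h)}$. If $m_h>0$, the ratio $t^{m_h}S_{v(h)}/S_{v(\bar h)}$ tends to $1$, and we absorb it in the coordinate $z'$ by \eqref{eq:scale}. If $m_h=0$, we define $r_{\bar h}$ by \eqref{eq:E3} and $r_{\bar h}(0)=r^0_{\bar h}$. In this way we obtain coordinates $z_h$ on the necks and functions $t_e(\tau)$, $r_h(\tau)$ satisfying \eqref{eq:E1}--\eqref{eq:E3} and
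\begin{equation}\label{eq:adapted}
z_hz_{\bar h}=t_h,\qquad q_\tau=S_{v(h)}\varphi^d_{m_h,r_h}(z_h)\qquad\text{for all } h\in H.
\end{equation}
For $\tau=0$ they reduce to the fixed data. Hence for each $v$ the differential $q_\tau/S_v$ defines a collared deformation.

{\em Step 3: the components.} The operations in Proposition~\ref{prop:vertex}(iii) preserve \eqref{eq:E1}--\eqref{eq:E3} and \eqref{eq:adapted}, in the following sense.
\begin{itemize}
\item Rescaling at $v$ changes $S_v$, the $z_h$ and $r_h$ with $v(h)=v$, and the adjacent $t_e$.
\item Translating $z_h$ with $m_h=0$ multiplies $z_h$ and $t_h$ by a function of $\tau$.
\item If $h\in R$ and $m_h=-d\ell<0$, the field dual to $\varphi_{m_h,r_h}(z_h)$ extends to the whole neck as
$$\frac{z_h^\ell}{r_hz_h^\ell-1}\Big(z_h\frac{\partial}{\partial z_h}-z_{\bar h}\frac{\partial}{\partial z_{\bar h}}\Big).$$
This field is holomorphic and preserves $q_\tau$ and $z_hz_{\bar h}$. So translating $z_h$ is a change of coordinates on the neck, which also changes $z_{\bar h}$.
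\end{itemize}
Only the last operation affects the collared deformation at another vertex. That vertex is $v(\bar h)$, and $n_{v(\bar h)}<n_{v(h)}$ by \eqref{eq:orders}. We apply Proposition~\ref{prop:vertex}(iii) to the vertices in order of decreasing $n_v$, so that no vertex is disturbed once it has been treated.

We get an arc $w(\tau)$ in $W$ such that our family, with its differential, is obtained by plumbing with parameters $(w(\tau),S(\tau),t(\tau))$. This identification is the identity on the central fiber. Equation \eqref{eq:E4} holds because $r(w_v)\in\Rc_v$. So $([S],t,r)\in Y^*_m$ for $\tau\neq0$. Letting $\tau\to0$ shows that $m$ is admissible. By the universal property of $\Uc$, we have $\gamma=\Psi_m(w,[S],t)$.
\end{proof}

\subsection*{Proof of Theorem~\ref{th:local}}
\begin{proof}
By Lemma~\ref{lm:finite} and Proposition~\ref{prop:embedding}, $\bigcup\Zc_m$ is a closed analytic subgerm of $\IVC$. If it missed a branch, the curve selection lemma would give an arc contradicting Proposition~\ref{prop:arcs}. So it is the whole germ.

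A point $(C',[q'])$ of the stratum near $\yy$ has a {\em winding number} at each $h$, namely the degree of $q'/(du_h/u_h)^d$ along a circle $|u_h|=\mathrm{const}$ in the neck. It is locally constant and does not depend on the choice of $u_h$. By \eqref{eq:glue} it equals $m_h$ on $\Psi_m(\Yc^*_m)$. By \eqref{eq:E1} and \eqref{eq:E3}, a point of $\Yc_m$ with all $t_e\neq0$ lies in $\Yc^*_m$. So the sets $\Psi_m(\Yc^*_m)$ partition the stratum near $\yy$ into open and closed subsets, with closures $\Zc_m$. This proves (i). Part (ii) follows from Lemma~\ref{lm:product} and Proposition~\ref{prop:embedding}.

For (iii) put $\Yc'_m=\{(w,t):(t,r(w))\in Y'_m\}$. The proofs of Lemma~\ref{lm:product} and Proposition~\ref{prop:embedding} apply to $\psi:\Yc'_m\to\Uc$ once $S$ is dropped. An arc of $\DMC$ through $\xx$ that lies generically in the stratum lifts to $\IVC$ by properness. By Proposition~\ref{prop:arcs} it lies in some $\psi(\Yc'_m)$. We conclude as before.
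\end{proof}

\section{Proof of Theorem~\ref{th:CM}}\label{sec:proof:CM}
\subsection{The Cohen--Macaulay model}
Part (b) and the local statements of (a) follow from Theorem~\ref{th:local} and Proposition~\ref{prop:CM}. We now glue the sheets.

Let $\yy'$ be a point of $\IVC$ near $\yy$, with underlying curve $C'$. We claim that two branches at $\yy'$ lie in the same sheet at $\yy'$ if and only if they lie in the same sheet $\Zc_m$ at $\yy$. If they lie in the same $\Zc_m$, their winding numbers agree on all the necks, and in particular at the nodes of $C'$. Conversely, suppose that they have the same twist at $\yy'$, and take an arc in each of them. By Step~1 of Proposition~\ref{prop:arcs}, on each component of $C'$ the rescaled differentials converge to limits with the same divisor. These limits are therefore proportional. They determine the winding numbers on the necks that are smooth in $C'$. This proves the claim.

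It follows that the rings $\prod_m\Oc_{\Zc_m,\yy}$ are the stalks of a coherent sheaf of subalgebras of the normalization of the structure sheaf. This sheaf is independent of all choices. Its analytic spectrum is locally the disjoint union of the sheets. So it is finite and unramified over $\IVC$, it is an isomorphism over the stratum, and it is Cohen--Macaulay when $d=1$. The same argument applies to $\DMC$. This proves (a).

\subsection{A normalization which is not Cohen--Macaulay}
Let
$$\Theta=\{T_1^3+T_2^3+T_3^3=0,\ \ b_1T_1^3+b_2T_2^3=0\}\subset\C^3\times\C^2 .$$

\begin{Lemma}\label{lm:Theta}
The variety $\Theta$ is irreducible of dimension $3$, and its normalization is not Cohen--Macaulay over the origin.
\end{Lemma}
\begin{proof}
Let $F\subset\Pb^2$ be the Fermat cubic. The triples $(p,T,b)$ with $p\in F$, $T$ on the line $p$, and $b_1p_1^3+b_2p_2^3=0$ form a vector bundle $\mathcal V$ of rank two over $F$. The projection $\mathcal V\to\Theta$ is proper, surjective and birational. Its only fiber of positive dimension is the zero section $F$, which lies over the origin. So the normalization $\widetilde\Theta$ has a single point $o$ over the origin, and $\widetilde\Theta\setminus\{o\}\simeq\mathcal V\setminus F$. Since $\widetilde\Theta$ is affine and $F$ has codimension two in the smooth variety $\mathcal V$, we get
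$$H^2_{\{o\}}(\Oc_{\widetilde\Theta})=H^1(\mathcal V\setminus F,\Oc)\supset H^1(\mathcal V,\Oc)\supset H^1(F,\Oc)\neq0 .$$
Hence the depth at $o$ is $2$.
\end{proof}

Let $d=1$. Take curves $A_1,A_2,A_3$ of genera $4,3,4$, with holomorphic $1$-forms all of whose zeros are double. Take rational curves $P_1,P_2,P_3$. For each $(j,i)\neq(2,3)$, attach one of the double zeros of $A_j$ to $P_i$. The resulting curve has genus $14$.

On $P_i$ choose a general $1$-form with poles of order $4$ at the nodes, subject to having no residue at the node with $A_2$. By Bertini's theorem its zeros are simple, and we mark them. Its residue at the node with $A_1$ is not zero. This defines a twist, equal to $3$ at all the half-edges of the $A_j$. Let $q$ equal the given forms on the $A_j$, and zero on the $P_i$.

Write $t_{ji}$ for the parameter of the node between $A_j$ and $P_i$, and $r_{ji}$ for the residue variable on $P_i$ at that node. Equation \eqref{eq:E2} eliminates the residues on the $A_j$, and \eqref{eq:E4} at $P_i$ eliminates $r_{3i}$. The remaining equations are
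$$S_{P_i}=t_{ji}^3S_{A_j},\qquad \sum_ir_{1i}t_{1i}^3=0,\qquad r_{21}t_{21}^3+r_{22}t_{22}^3=0,$$
since the equation at $A_3$ follows from these. Near $y_m$, the $r_{1i}$ and the ratios of the $S_{A_j}$ are units. Put $T_i=r_{1i}^{1/3}t_{1i}$ and $b_i=r_{2i}/r_{1i}$. For each choice of cube roots in $t_{ji}=(S_{A_1}/S_{A_j})^{1/3}t_{1i}$, we get the product of $(\Theta,0)$ with a smooth germ. The locus $T_1T_2T_3\neq0$ is dense in $\Theta$. So the twist is admissible, and $(Y_m,y_m)$ is the union of these products. Lemma~\ref{lm:Theta} gives the first claim of (c).

\subsection{A sheet which is not Cohen--Macaulay}
Let $d=2$. Attach two points of an elliptic curve carrying $dz^2$ to the points $0,\infty$ of a rational curve carrying $(1+z^4)z^{-4}dz^2$, and mark the four zeros. Let $q$ be non-zero on the elliptic curve only. The twist equals $2$ at both half-edges of the elliptic curve, which is the only Abelian vertex. The residues $r^0_1,r^0_2$ on the rational curve vanish. The equations reduce to
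$$t_1^2=t_2^2,\qquad t_1r_1+t_2r_2=0 .$$
So $Y_m$ is the union of the planes $\{t_1=t_2,\ r_1=-r_2\}$ and $\{t_1=-t_2,\ r_1=r_2\}$. They meet only at $y_m$, so $Y_m$ is not Cohen--Macaulay there. This completes the proof of Theorem~\ref{th:CM}. \qed

\section{Intersections of sheets}\label{sec:Murphy}
We now prove Theorem~\ref{th:Murphy}. Two twists on the same curve differ by a principal divisor on each component. We use this to make the sheets through a point record a projective embedding of one of the components.

\subsection{Preliminaries}
By Vakil~\cite[Th.~1.1]{Vak}, every singularity of a scheme of finite type over $\Z$ occurs, up to smooth morphisms, on a Hilbert scheme of smooth connected curves in a projective space. A complex point can be transported along a chain of smooth morphisms of pointed schemes, because the residue fields are finitely generated. We thus obtain a smooth connected complex curve $X\subset\Pb^M$ whose Hilbert scheme germ agrees with $(T_\C,p)$ up to smooth factors. If $X$ is rational, this germ is smooth, and we replace $X$ by a plane cubic. So we may assume that $X$ has genus $g_X\geq1$.

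\begin{Lemma}\label{lm:general}
Let $\Lambda_1,\dots,\Lambda_k$ be linear systems, each of which embeds $X$, and let $(G_1,\dots,G_k)\in\prod\Lambda_j$ be very general. Then every principal divisor supported on $\bigcup G_j$ is an integral combination of the $G_j$.
\end{Lemma}
\begin{proof}
Let $\widetilde\Lambda_j$ be the variety of reduced members of $\Lambda_j$ with an ordering of their points. It is irreducible by the uniform position theorem~\cite[Ch.~III, \textsection1]{ACGH}. For each vector of integers $(a_p)$, the condition $\sum a_pp\sim0$ defines a closed subset of $\prod\widetilde\Lambda_j$. It suffices to show that this subset is proper when $a_p\neq a_{p'}$ for two points $p,p'$ of the same $G_j$.

If it were not proper, exchanging $p$ and $p'$ would give $(a_p-a_{p'})(p-p')\sim0$ identically. The class of $p-p'$ would then be constant on $\widetilde\Lambda_j$. Since $\deg G_j\geq3$, reordering would give $p-p'\sim p-p''$ for a third point $p''$. This is impossible for $g_X\geq1$.
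\end{proof}

\subsection{Construction of the point}
Let $A$ be a very general effective divisor on $X$ of large degree $\nu$. Let $D_0,\dots,D_M$ be the sections of $X$ by very general hyperplanes, which we take as coordinate hyperplanes. Put $D=\sum D_j$, and let $B$ be a very general member of the very ample non-special system
$$|dK_X+(d+1)A+(d-1)D-D_0| .$$
All these divisors are reduced and pairwise disjoint. For $0\leq j\leq M$ there is a $d$-differential $q^j_X$ on $X$ with
\begin{equation}\label{eq:qj}
\mathrm{div}(q^j_X)=B+D_j-(d-1)D-(d+1)A .
\end{equation}

Attach an elliptic curve $X^+$ to $X$ at the $\nu$ points of $A$. Choose on $X^+$ a $d$-differential $q^+$ which has order $1-d$ at the nodes and simple zeros elsewhere, and mark these zeros. There are none if $d=1$. Put $Q=D\cup B$ if $d=1$. If $d\geq2$, put $Q=D$ and mark the points of $B$. Attach a rational curve $X^-$ to $X$ at all the points of $Q$. The curve $C=X^+\cup X\cup X^-$ has genus
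$$g=g_X+\nu+|Q|-1,$$
which takes infinitely many values as $\nu$ grows. Put all the remaining marked points of the signature $\kappa$ on $X^-$. When $d\geq2$, their number is $(d+1)|Q|+\deg X-2d>0$. Let $\yy=(\xx,[q])$, where $q=q^+$ on $X^+$ and $q=0$ on the other two components.

Each $q^j_X$ defines a twist $m^j$ at $\yy$, since on $X^-$ the only condition is the degree. This twist equals $1$ at the half-edges of $X^+$. At a point $e\in Q$, on the side of $X$, it equals $2$ if $e\in D_j\cup B$, and $1$ otherwise.

\begin{Lemma}\label{lm:twists}
The admissible twists at $\yy$ are exactly $m^0,\dots,m^M$. The sheet $\Zc_j$ of $m^j$ has smooth branches, and their scheme-theoretic intersection is the smooth germ $\Zc_j\cap\{t_e=0,\ e\in Q\}$. The germ $\Zc_j\cap\{t=0\}$ is also smooth.
\end{Lemma}
\begin{proof}
Let $m$ be admissible. Its values on the edges of $A$ are determined by $q^+$. Write $m_e$ for its value at $e\in Q$ on the side of $X$. By degree, $\sum m_e=\sum m^0_e>0$. So all the $m_e$ are positive by Lemma~\ref{lm:finite}. The divisor $\sum(m_e-m^0_e)e$ is principal. By Lemma~\ref{lm:general} it equals $bB+\sum a_jD_j$ for some integers $b,a_j$. Since $A$ is very general, the classes of $B$ and $D_0$ are independent in $\mathrm{Pic}(X)$. So $b=0$ and $\sum a_j=0$. Positivity gives $a_0\geq-1$, and $a_j\geq0$ for $j\geq1$. Hence $m$ is one of the $m^j$.

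Now let $m=m^j$. Equation \eqref{eq:E1} says that the $t_a$, for $a\in A$, are all equal to $S_X/S_{X^+}$, and that the $t_e^{m_e}$, for $e\in Q$, are all equal to $S_{X^-}/S_X$. Equation \eqref{eq:E2} eliminates the $r_h$ with $m_h>0$. If $d\geq2$, no vertex is Abelian, since each has a simple zero. If $d=1$, then on $Y^*_m$ equation \eqref{eq:E4} says that the residues on $X$ along $A$ add up to zero, as do the residues on $X^-$. The vector $r^0$ satisfies these two conditions by the residue theorem.

So $m$ is admissible, and $(Y_m,y_m)$ is the product of three germs: a linear space of residues, a line with coordinate $t_a$, and the curve $\{t_e^{m_e}=t_{e'}^{m_{e'}},\ e,e'\in Q\}$. This curve is the union of the smooth curves
$$t_e=\pm\theta\ \text{ if } m_e=2,\qquad t_e=\theta^2\ \text{ if } m_e=1 .$$
At least two edges have $m_e=2$, so two of these curves have distinct tangents. Hence their common intersection is the reduced origin. The lemma now follows from Theorem~\ref{th:local}(ii).
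\end{proof}

\subsection*{Proof of Theorem~\ref{th:Murphy}}
\begin{proof}
By Lemma~\ref{lm:twists} all the branches at $\yy$ are smooth. Their intersection $I$ lies over the smooth subspace $\Uc_Q\subset\Uc$ where the nodes of $Q$ persist.

We first show that $t_a=0$ on $I$ for $a\in A$. Choose $e\in D_1$, and trivialize the tautological line bundle near $\yy$. Over $\Uc_Q$, expand the universal differential on the branch of $e$ that belongs to $X$, as
$$(\phi_0+\phi_1u+\cdots)(du/u)^d.$$
On $\Zc_j$, over $\Uc_Q$, this differential equals $S_Xz^{m^j_e}(dz/z)^d$. Since $m^1_e=2$, the function $\phi_1$ vanishes there for $j=1$. Since $m^0_e=1$, for $j=0$ it is a unit times $S_X$, and hence a unit times $t_a$. So $t_a=0$ on $I$, and
$$I=\bigcap_j\big(\Zc_j\cap\{t=0\}\big).$$

The locus of $\Uc$ where all the nodes persist is the product $\Def(X^+)\times\Def(X)\times\Def(X^-)$ of the Kuranishi spaces of the pointed components. Let $\Tc_j\subset\Def(X)$ be the closed subspace on which the divisor \eqref{eq:qj} remains $d$-canonical, with its natural scheme structure. It is smooth. Indeed, $B$ is a reduced member of a non-special system. So $\Tc_j$ is \'etale over a projective bundle over the deformation space of $(X,A,D)$.

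Let $\Tc^+\subset\Def(X^+)$ be the smooth locus given by Proposition~\ref{prop:vertex}(iv) for $q^+$. By the same proposition and Lemma~\ref{lm:twists}, the germ $\Zc_j\cap\{t=0\}$ is a section of $\Pb\Hb$ over $\Tc^+\times\Tc_j\times\Def(X^-)$. This section is given by the deformation of $q^+$, extended by zero. It depends only on the first factor, and not on $j$. Therefore
$$I\simeq\Tc^+\times\Tc\times\Def(X^-),\qquad\text{where }\ \Tc=\bigcap_j\Tc_j .$$

The space $\Tc$ classifies the deformations of $(X,A,B,D_0,\dots,D_M)$ in which $\Oc(D_j)\simeq\Oc(D_0)$ for all $j$, and in which $B$ stays in the system $|dK+(d+1)A+(d-1)D-D_0|$. This system is non-special, so forgetting $B$ and then $A$ is a smooth morphism $\Tc\to\Tc'$. Here $\Tc'$ classifies the deformations of $(X,D_0,\dots,D_M)$ with $\Oc(D_j)\simeq\Oc(D_0)$ for all $j$.

The choices of these isomorphisms form a $(\C^*)^M$-torsor over $\Tc'$. Such a choice gives $M+1$ sections of one line bundle, and hence a deformation of the embedding $X\subset\Pb^M$. Conversely, $X$ is transverse to the coordinate hyperplanes, so a deformation of $X$ in $\Pb^M$ determines the divisors $D_j$ and the isomorphisms. The germ of this torsor is thus the germ of the Hilbert scheme at $X$. It follows that $I$ and $(T_\C,p)$ agree up to smooth factors.
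\end{proof}

\end{document}
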